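# Non-Fuchsian local minima of Hausdorff dimension on quasi-Fuchsian space

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every closed surface of sufficiently large genus, the Hausdorff dimension of the limit set has infinitely many mapping class group orbits of non-Fuchsian local minima on quasi-Fuchsian space. This answers negatively the question whether all its critical points are Fuchsian.

## 1. Introduction

Let $S$ be a closed oriented surface of genus $g\ge2$. Let $AH(S)$ be the space of conjugacy classes of discrete faithful representations $\pi_1S\to PSL_2\mathbb C$, and let $QF(S)\subset AH(S)$ be quasi-Fuchsian space. The Hausdorff dimension $\delta$ of the limit set is real analytic on $QF(S)$ [R], and takes its minimum value $1$ exactly on the Fuchsian locus [Bow]. Does it have any other critical point? The following was known.

- Bridgeman [Br] used the pressure metric to show that $\delta$ has no local maximum.
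- He and Nie [HN] carried this over to hyperbolic components of polynomials. They also gave a criterion for non-criticality and proposed it as an approach to the question for $QF(S)$.
- Bridgeman, Canary and Sambarino [BCS] write that "one might hope" there are no other critical points. They prove this for groups with a moderately bent component of the domain of discontinuity, and hence on an explicit neighbourhood of the Fuchsian locus.

Local minimality at round limit sets in other deformation spaces is studied in [DSV]. I know of no earlier example of a non-Fuchsian critical point in $QF(S)$.

**Theorem A.** *For every $a<2$ there is $g_0$ such that the following holds for every $g\ge g_0$.*

1. *The function $\delta$ has infinitely many mapping class group orbits of non-Fuchsian local minima on $QF(S)$, all with $\delta>a$.*
2. *For some $t<2$, the set $\{\delta<t\}\subset QF(S)$ has infinitely many mapping class group orbits of connected components.*

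The proof also requires the following result.

**Theorem B.** *If $\rho\in AH(S)$ is geometrically finite, has a cusp, and has $\delta(\rho)>1$, then $\rho$ is a limit of quasi-Fuchsian representations of strictly smaller dimension.*

We do not estimate $g_0$. Small genus and the polynomial analogue are not settled here.

**Outline.** We build a compact subset of $AH(S)$ that cannot be left without raising $\delta$. A few curves, the *walls*, are nearly elliptic and cannot become elliptic. A few others, the *sensors*, have very wide Margulis tubes, and narrowing any of these tubes raises $\delta$. We arrange that every motion of a certain finite set of traces either hits a wall or narrows a sensor. A chain of curves, the *zipper*, turns control of these traces into compactness. The remaining degrees of freedom have too little effect on $\delta$ to compensate for a narrowed sensor. Theorem B then places the minimum in $QF(S)$.

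## 2. Standard facts

Write $\lambda_0\le\lambda_1$ for the first two min–max values of $-\Delta$, and $\mathcal R(f)=\int|\nabla f|^2/\int f^2$.

**(F1)** If $\rho\in AH(S)$ has $\lambda_0>0$, then $\rho$ is geometrically finite [Bon, C] and $\lambda_0=\delta(2-\delta)$ [Su]. A geometrically finite manifold of infinite volume with $\lambda_0<1$ has $0<\lambda_0<\lambda_1\le1$. Its positive $L^2$ eigenfunction is the Poisson integral of a nonatomic $\delta$-conformal measure [LP, Su]. Elementary manifolds have $\lambda_0=1$.

**(F2)** If $\rho\in AH(S)$ is geometrically finite with $r$ cusps, the traces of the cusp generators have independent differentials on the character variety. Indeed, their common kernel is the parabolic cohomology, whose dimension is $6g-6-r$, that of the Teichmüller space of the conformal boundary [K, Ch. 8].

**(F3)** Given $S$ and $\varepsilon>0$, there is $k_0$ with this property [Mi, Theorem B]. If $\rho\in AH(S)$, and two simple curves of $\rho$-length at most $1$ have projections at distance at least $k_0$ in the annular complex of a curve $x$, then $x$ has length at most $\varepsilon$.

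**(F4)** If finitely many simple curves fill $S$, the subset of $AH(S)$ where they all have length at most $1$ is compact. This follows from the theorems of Morgan–Shalen and Skora; see [K].

We also use Thurston's Dehn filling theorem [T], and the Ehresmann–Thurston principle that a geometric structure on a compact manifold deforms with its holonomy [CEG].

**Lemma 1.** *Let $X$ be a possibly incomplete hyperbolic 3-manifold with holonomy $h$, and let $0\ne f\in C_c^\infty(X)$. If $h_k\to h$ and $h_k$ takes values in a torsion-free Kleinian group $\Gamma_k$, then $\limsup\lambda_0(\mathbb H^3/\Gamma_k)\le\mathcal R(f)$.*

*Proof.* After a perturbation of the metric tending to zero, a neighbourhood of the support has a local isometry $p$ to $\mathbb H^3/\Gamma_k$. The function $y\mapsto(\sum_{p(x)=y}f(x)^2)^{1/2}$ has the same $L^2$ norm as $f$ and no larger energy. ∎

**Lemma 2.** *Let $N$ be geometrically finite of infinite volume, with $\lambda_0<1$. Suppose that for each $\varepsilon>0$ the hyperbolic manifolds $N_k$ eventually carry functions $\psi_1,\psi_2$ such that:*

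- *$\psi_1^2+\psi_2^2=1$ and $|\nabla\psi_j|\le\varepsilon$;*
- *$\operatorname{supp}\psi_1$ embeds in $N$ with metric distortion at most $1+\varepsilon$;*
- *each component of $\operatorname{supp}\psi_2$ embeds isometrically in an elementary manifold.*

*Then $\liminf\lambda_j(N_k)\ge\lambda_j(N)$ for $j=0,1$.*

*Proof.* Use (F1) and the identity $\int|\nabla f|^2=\sum_j\int(|\nabla(\psi_jf)|^2-|\nabla\psi_j|^2f^2)$. For $\lambda_1$, impose the single linear condition that $\psi_1f$ be orthogonal to the ground state of $N$. ∎

This applies to long Dehn fillings, with $\psi_j$ slowly varying functions of the depth in the filled cusps.

## 3. Proof of Theorem B

Let $N$ be the quotient manifold and $u$ its ground state. Put $\lambda=\lambda_0(N)$ and $\alpha=\delta-\frac12\in(\frac12,\frac32)$. The same exponent occurs for quadratic polynomials in [HZ]. For continuity of $\delta$ under cusp opening, see [Mc].

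**Opening the cusps.** By (F2) there is an analytic family $\rho_t$, with $t$ real and $\rho_0=\rho$, in which each cusp generator has the following form in its own half-space coordinates $(z,y)$:
$$\gamma_t^n=\begin{pmatrix}C_n&S_n\\ itS_n&C_n\end{pmatrix},\qquad C_n=\cosh(n\sqrt{it}),\quad S_n=\frac{\sinh(n\sqrt{it})}{\sqrt{it}}.$$
For real $x\neq0$,
$$|\sinh(e^{\pm i\pi/4}x)|^2=\tfrac12(\cosh\sqrt2x-\cos\sqrt2x)>x^2.\tag{1}$$
Thus $|S_n|\ge|n|$. Also $C_n/S_n=O(|n|^{-1}+|t|^{1/2})$. So for $|n|$ large and $t$ small, $\gamma_t^n$ moves any given bounded set close to $\infty$.

Put $r^2=(\operatorname{Im}z)^2+y^2$. Choose $R$ so that the finite limit points lie in $|\operatorname{Im}z|\le R/2$ and the cusp regions $\{r\ge R\}/\langle\gamma_0\rangle$ embed disjointly. Removing the regions $r>2R$ leaves a manifold $N'$ which, together with its conformal boundary, is compact. Its structure deforms smoothly with $\rho_t$, up to that boundary.

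The compact model $\{r\le2R\}/\langle\gamma_0\rangle$ deforms too. By the displacement property it embeds in the solid torus $(\overline{\mathbb H^3}\setminus\operatorname{Fix}\gamma_t)/\langle\gamma_t\rangle$. Attach its complement to $N'$ along the annulus $r=2R$. By van Kampen's theorem this leaves the fundamental group unchanged. The result is a convex cocompact manifold $N_t$ with holonomy $\rho_t$.

We may equally cut at arbitrarily large $r$. Lemma 2, with functions of $\log r$, therefore gives $c>0$ with $\lambda_1(N_t)\ge\lambda+c$ for small $t$.

**An exact solution in the thin part.** Write $u=\int\big(y/(|z-\zeta|^2+y^2)\big)^\delta d\mu(\zeta)$. Let $v$ be the same integral over $I=\{0\le\operatorname{Re}\zeta<1\}$. Set
$$U_t=\sum_{n\in\mathbb Z} v\circ\gamma_t^{-n}=y^\delta\int_I\sum_nF_n(t)\,d\mu,$$
$$F_n(t)=\Big(|(itS_n\zeta+C_n)z-C_n\zeta-S_n|^2+|itS_n\zeta+C_n|^2y^2\Big)^{-\delta}.$$
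Then $U_0=u$ and $(\Delta+\lambda)U_t=0$. On the attached piece $U_t$ vanishes to order $\delta$ at the conformal boundary, so it is in $L^2$ there.

Let $(z,y)$ range over a bounded set with $r\ge3R/4$. Since $\partial_t|S_n|^2=0$ at $t=0$, we have $F_n'(0)=O(|n|^{1-2\delta})$. We always have $F_n(t)=O(|n|^{-2\delta})$, and $F_n''(t)=O(|n|^{4-2\delta})$ when $n^2|t|\le1$. With $x=n|t|^{1/2}\ne0$, it follows that
$$|t|^{-\delta}\big(F_n(t)-F_n(0)-tF_n'(0)\big)=O\big(|x|^{-2\delta}\min(x^4,|x|)\big).$$
This bound is integrable. As $t\to0$ with $x$ fixed, the left side tends to $|\sinh(e^{i\pi/4}x)|^{-2\delta}-|x|^{-2\delta}$. Its first two derivatives in $(z,y)$ obey the same bound and tend to zero. The term $n=0$ is smooth in $t$. Dominated convergence gives, in $C^2$,
$$y^{-\delta}(U_t-u)=tG+\kappa|t|^\alpha+o(|t|^\alpha),$$
where $G$ is smooth and, by (1),
$$\kappa=\mu(I)\int_{\mathbb R}\big(|\sinh(e^{i\pi/4}x)|^{-2\delta}-|x|^{-2\delta}\big)dx<0.$$

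**Conclusion.** Let $\chi(r)$ rise from $0$ to $1$ on $[R,2R]$. Define $u_t$ on $N_t$ to be $u$ away from the cusp regions, $(1-\chi)u+\chi U_t$ on the collars, and $U_t$ on the attached pieces. Then $E_t=-(\Delta+\lambda)u_t$ is supported in $N'$, with $\|E_t\|_2=O(|t|+|t|^\alpha)$. Moreover
$$\langle E_t,u_t\rangle=At+B|t|^\alpha+o(|t|^\alpha),\qquad B=-\sum_{\rm cusps}\kappa\int u\,(\Delta+\lambda)(\chi y^\delta).$$
By Green's formula the last integral equals $-\int_{r=2R}y^{2\delta}\partial_{\mathbf n}(u/y^\delta)$, with $\mathbf n$ pointing into the cusp. This is positive because $u/y^\delta$ strictly decreases with $r$. Thus $B>0$.

Choose the sign of $t$ so that $At\ge0$. If $\lambda_0(N_t)\le\lambda$, there is no spectrum in $(\lambda,\lambda+c)$, whence $\|E_t\|_2^2\ge c\langle E_t,u_t\rangle$. This fails for small $t\neq0$. So $\lambda_0(N_t)>\lambda$, that is, $\delta(\rho_t)<\delta(\rho)$. ∎

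## 4. Stacks of flips

Triangulate the sphere with $g+1$ vertices, remove small discs about the vertices, and double. We obtain $S$, and the edges become a pants decomposition.

A *stack* is a finite sequence of diagonal flips in which every initial edge is eventually flipped. A *curve* of the stack is an edge during one maximal interval of its existence. It is *hidden* if it is both born and killed by flips. To *flip-flop* an edge is to flip it and flip it back. This kills one curve, creates and kills an *intermediate* curve, and creates a new curve on the old edge.

Remove each hidden curve from $S\times[0,1]$, at a level within its lifetime, and make the initial and final curves rank one cusps. By Agol's construction [A], the resulting manifold $M$ is a union of *blocks*, one per flip, glued along totally geodesic thrice-punctured spheres. A block is the double of a regular ideal octahedron along four alternate faces. If a flip is viewed as a tetrahedron, the six cusps and four boundary pants of its block correspond to the edges and faces.

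For a curve $x$ of small complex length $\ell_x$, put $\epsilon_x=\cosh(\ell_x/2)-1$. The block group is the even subgroup of the group generated by reflections in four mutually tangent planes. Its deformations are described by the Gram matrix $G$, with $G_{ii}=1$ and $G_{ij}=-1-\epsilon_{ij}$. Since $\det G=-16\neq0$ at $\epsilon=0$, the six $\epsilon_{ij}$ are local holomorphic coordinates on its character variety. Fix a small polydisc in this chart.

For positive real $\epsilon$, the angle $\theta$ between the two pants at the edge $12$ satisfies the sine law
$$\frac{\sin^2\theta}{\sinh^2(\ell_{12}/2)}=\frac{-\det G}{\det G_{123}\det G_{124}},$$
where $G_{123},G_{124}$ are principal submatrices. So for a curve $x$ of a block $B$, the ratio $t_{B,x}=\theta/\ell_x$ is holomorphic in $\epsilon$. At zero, $d\log\det G$ is half the sum of the six $d\epsilon_{ij}$, and $d\log\det G_{123}$ is the sum of its three. Hence
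$$t_{B,x}=\frac12+\frac18\Big(\epsilon_{\text{opposite }x}-\sum_{y\text{ adjacent to }x}\epsilon_y\Big)+O(|\epsilon_x|+|\epsilon|^2).\tag2$$

For hidden $x$, put $\tau_x=\sum_{B\ni x}t_{B,x}$, and call $\operatorname{Re}\tau_x$ its *width*. Pants groups are determined by their three traces and have trivial centralizers, so the $\epsilon$'s determine the holonomy of any connected union of blocks. If the surface longitude of $x$ has holonomy $\exp X$, its suitably oriented meridian has holonomy $\exp(i\tau_xX)$. For real $\epsilon>0$ this is addition of angles, and the general case follows by analytic continuation.

*Filling $x$ with coefficient $n$* kills the meridian times the $n$-th power of the longitude. Topologically this reglues a level surface by $\pm n$ Dehn twists. So filling all hidden curves gives back $S\times[0,1]$. Thurston's theorem, applied to the double, shows that long fillings are hyperbolic with geodesic boundary, with small $\epsilon$ satisfying
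$$\epsilon_x=\cos\frac{\pi}{n+i\tau_x}-1.\tag3$$

## 5. The construction

We define a stack depending on integers $H,D$ and an even integer $w$. Triangles are sometimes named by their three edges.

**Wires.** A wire on an edge $s=PQ$ is the polygon $P,A_{-w},\dots,A_w,Q$, triangulated from $Q$, with a full binary tree of triangles of $w$ generations glued to each side $A_lA_{l+1}$. To *run* it:

1. Flip-flop $QA_{-w}$ a total of $H$ times. The intermediate curves are *trimmers*.
2. Flip $QA_l$ to $PA_{l+1}$ for $l=-w,\dots,w-1$. These are the *wire blocks*, and each contains $s$.
3. Flip-flop $A_0A_1$ a total of $D$ times. These blocks form the *reservoir*.

The central triangle is $QA_0A_1$ before running and $PA_0A_1$ afterwards. For $j\le w/2$, its ball of radius $j$ in the dual graph is a ball in the trivalent tree. *Round $j$* flip-flops each interior edge of this ball once. We use the same order for all wires.

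**Probes.** Let $c_0$ be a boundary edge of a triangle that has another edge $r_0$, the *target*. A probe at $c_0$ consists of triangles $(c_j,s_j,r_{j+1})$ for $0\le j\le3$, triangles $(r_j,c_j,*)$ for $1\le j\le3$, and a wire on each $s_j$. Here $*$ and $r_4$ are boundary edges. In the quadrilateral with diagonal $c_j$, we place $r_{j+1}$ opposite $r_j$, so that $s_j$ is adjacent to $r_j$. To run the probe:

1. Flip-flop $r_1,r_2,r_3,s_0,\dots,s_3$.
2. Flip-flop $c_0,\dots,c_3$, and run the four wires.
3. Repeat step 1.

The curves $r_1,r_2,r_3$ present during step 2 are *relays*. The curves $s_j$ present then are *sensors*.

**The polygon $\Pi$.** Start with the *strip* of triangles $V_{j-1}V_jV_{j+1}$, $1\le j\le11$. Its edges are $p_j=V_{j-1}V_j$ for $j\le12$ and $q_j=V_{j-1}V_{j+1}$ for $j\le11$. Glue a triangle to $p_{12}$, and glue a quadrilateral with diagonal $e$ to $p_1$.

Glue a triangle $(q_j,a_j,b_j)$ to each $q_j$, with $a_j$ ending at $V_{j+1}$. Replace $q_j$ by its flip $q_j^-$, and attach probes at $a_j$ and $b_j$. This is the initial triangulation of $\Pi$. Its *core* is the following sequence.

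1. Flip-flop $p_1,\dots,p_{12}$.
2. Run the probes at the $a_j$, with targets $p_{j+1}$.
3. Flip each $q_j^-$ to $q_j$.
4. Run the probes at the $b_j$, with targets $q_j$.

From now on $p_j,q_j$ denote the curves present at the end of the core.

**The middle of the stack.** Take a second copy $\Pi'$, on which everything is done in reversed time. Embed $\Pi$ and $\Pi'$ disjointly in the sphere. Triangulate the remaining annulus simplicially, with no new edge joining two vertices of one polygon. By adding vertices there, we obtain every sufficiently large genus.

Perform rounds $1,\dots,w/2$ on every wire, then both cores, then rounds $w/2,\dots,1$ on every wire. Call the final triangulation $\mathcal T^+$.

**The top of the stack.** Continue from $\mathcal T^+$ in three stages, using the labels of $\Pi$.

- *Zipper.* Flip-flop once every edge other than the $p_j$, the $q_j$ and $e$. Then flip $e$. Choose the order so that each edge before $e$ shares a triangle with a later one. Such an order exists because the triangles outside the strip are connected in the dual graph.
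- *Lock.* Let $OV_0V_1$ be the triangle now outside $p_1$, and write $z_j=OV_j$. The flip of $e$ is $z_0$ or $z_1$. Flip $p_j$ to $z_{j+1}$ for $j=1,\dots,11$. Then flip $z_j$ to $z_j'$ for $j=3,6,9,12$. No two of these last four edges share a triangle.
- *Caps.* Flip once each of the eight *walls* $z_2,z_5,z_8,z_{11}$ and $z_3',z_6',z_9',z_{12}'$. Give the walls in each quadruple the signs $\sigma=+,-,-,+$.

The bottom of the stack is built in the same way from $\Pi'$, in reversed time.

**Filling coefficients.** The blocks of the middle and of the two locks, and their curves, are called *controlled*. In both copies we fill as follows.

| Curves | Coefficient |
|---|---|
| *geared* curves: the relays, $p_2,\dots,p_{11}$, and $z_3,z_6,z_9,z_{12}$ | $n$ |
| walls | $\sigma m$ |
| certain trimmers, called *active* | $m'$ |
| all other hidden curves, called *ordinary*, including the sensors | $k$ |

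The walls and the controlled curves that are not hidden are called *free*. The parameters will be chosen in the order $n,\ m,\ m',\ H,\ D,\ w,\ g,\ k$.

Let $N$ be obtained from $M$ by performing only the first three kinds of filling, and attaching a Fuchsian funnel to each boundary pants. Cut along all pants whose three cuffs are unfilled. Apart from funnels, the resulting *pieces* are:

- standard blocks;
- two-block pieces around active trimmers;
- finitely many pieces containing geared curves or walls, which do not depend on $m',H,D,w,g$.

So $N$ is hyperbolic once $n,m,m'$ are large. Write $\epsilon^*$ and $\tau^*$ for its coordinates.

## 6. Walls and sensors block every direction

In this section the ordinary coordinates are zero, and $\epsilon$ is the vector of geared and free coordinates. For a sensor $s$,
$$\tau_s=w+H+(\text{trimmer terms})+h_s(\epsilon),$$
where the holomorphic function $h_s$ is independent of all the parameters. For large $n$, the equations (3) for the geared curves determine their coordinates from the free ones, by contraction. Let $\epsilon^{(n)}=O(n^{-2})$ be the solution whose free coordinates vanish.

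**Lemma 3.** *For large $n$ there is $C_1$ such that any two solutions $\epsilon,\tilde\epsilon$ near $\epsilon^{(n)}$ satisfy*
$$\|\epsilon-\tilde\epsilon\|_\infty\le C_1\max_{s,z}\Big\{\operatorname{Re}\big(h_s(\tilde\epsilon)-h_s(\epsilon)\big),\ \sigma_z\operatorname{Im}(\tilde\epsilon_z-\epsilon_z)\Big\},$$
*where $s$ runs over the sensors and $z$ over the walls.*

*Proof.* By taking limits of normalized differences, it suffices to show that a tangent vector $v$ at $\epsilon^{(n)}$ vanishes if
$$\operatorname{Re}dh_s(v)\ge0\ \text{ for all }s,\qquad \sigma_z\operatorname{Im}v_z\ge0\ \text{ for all }z.$$
For geared $x$, differentiating (3) gives
$$v_x=\frac{\pi^2i}{n^3}(1+o(1))\,d\tau_x(v).\tag4$$
Here and below $o(1)$ refers to $n\to\infty$.

*Probes.* The relay $r_j$ meets $r_{j-1}$ in exactly two blocks, as the opposite edge. By (2),
$$d\tau_{r_j}(v)=(\tfrac14+o(1))v_{r_{j-1}}+O(|v_{r_j}|+|v_{r_{j+1}}|).$$
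Since $v_{r_4}=0$, descending induction in (4) gives $v_{r_j}=\frac{\pi^2i}{4n^3}(1+o(1))v_{r_{j-1}}$ for $j=3,2,1$.

The sensor $s_j$ is adjacent to $r_j$ in exactly two blocks, and the only other geared or free curve it can meet is $r_{j+1}$. Thus $dh_{s_j}(v)=-(\frac14+o(1))v_{r_j}$.

If $v_{r_0}\ne0$, these four numbers are nonzero and their successive arguments differ by $\pi/2+o(1)$. They cannot all have nonnegative real part. So $v$ vanishes on all relays and targets, in particular on all $p_j$ and $q_j$.

*The lock.* Write $v_j=v_{z_j}$ and $\|v\|=\max_{0\le j\le12}|v_j|$. For $1\le j\le10$, (4) now gives $d\tau_{p_{j+1}}(v)=0$. The two lock blocks containing $p_{j+1}$ are the tetrahedra $OV_{j-1}V_jV_{j+1}$ and $OV_jV_{j+1}V_{j+2}$. By (2),
$$v_{j+2}-2v_{j+1}-2v_j+v_{j-1}=o(\|v\|).\tag5$$
For $j=3,6,9,12$ we have $d\tau_{z_j}(v)=(\frac18+o(1))v_{z_j'}+O(\|v\|)$. So (4) gives
$$\frac{\pi^2}{8n^3}v_{z_j'}=-iv_j+o(\|v\|).\tag6$$

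Suppose nonzero vectors $v$ exist for arbitrarily large $n$. By (6) we may normalize $\|v\|=1$. A subsequence converges to a nonzero exact solution of the recurrence (5).

Its characteristic roots are $-1$ and $(3\pm\sqrt5)/2$. Their cubes are distinct, and are the roots of $X^3-17X^2-17X+1$. Therefore
$$v_j-17v_{j+3}-17v_{j+6}+v_{j+9}=0.$$
The imaginary parts of $v_2,v_5,v_8,v_{11}$ have weak signs $+,-,-,+$, so they all vanish. By (6), the real parts of $v_3,v_6,v_9,v_{12}$ vanish for the same reason. A real solution that vanishes at $j,j+3,j+6$ is zero, because the cubes are distinct. So the limit is zero, a contradiction.

The same argument applies to $\Pi'$. ∎

Fix such an $n$. As $m\to\infty$ we have $\epsilon^*\to\epsilon^{(n)}$, and (3) gives, for each wall,
$$\operatorname{Re}\epsilon_z^*=-\frac{\pi^2}{2m^2}+O(m^{-3}),\qquad 0<\sigma_z\operatorname{Im}\epsilon^*_z=O(m^{-3}).\tag7$$
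Fix $m$ large and put $\eta=m^{-3}$. Then Lemma 3 applies throughout $\|\epsilon-\epsilon^*\|_\infty\le m^{-2}$, each $h_s$ varies there by less than $1$, and
$$C_1\max_z\{2\eta,\ \sigma_z\operatorname{Im}\epsilon_z^*\}<m^{-2}.\tag8$$

By (2) and (3), each active trimmer adds $(1+o(1))\pi^2/(8m'^2)$ to the width of its sensor, as $m'\to\infty$. Fix $m'$ so that this increment lies in $(0,\eta)$. Then fix $H$ and the active trimmers so that **all sensor widths in $N$ agree to within $\eta$.**

## 7. Narrowing a sensor lowers $\lambda_0$

Put $\lambda=\lambda_0(N)$. Truncate each sensor cusp at a horotorus $T_s$ whose longitude has a small fixed length $\ell_0$, and call the remainder $N^\circ$. On $T_s$, let $x$ be the flat coordinate orthogonal to the longitude, with $x=0$ at the central wire block and $|x|\le\frac12\ell_0\operatorname{Re}\tau_s^*$.

Let $Z_s$ be the union of the reservoir of $s$, all blocks in the rounds of its wire, and its wire blocks with $|l|\le w/2$. The $Z_s$ are disjoint and mutually isometric. They consist of controlled blocks all of whose curves are ordinary. Let $K$ be the union of fixed compact cores of all the reservoir blocks.

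**Lemma 4.**

(a) *There is $C_0$, independent of $D,w,g$, with $\int_Nf^2\le C_0\big(\int_N|\nabla f|^2+\int_Kf^2\big)$ for all $f\in H^1(N)$.*

(b) *A reservoir carries a compactly supported function $f_D$ with $\mathcal R(f_D)\to0$ as $D\to\infty$.*

(c) *For fixed $D$ there are $c,C>0$, independent of large $w$ and of $g$, such that $\xi=\min(\operatorname{dist}_{N^\circ}(\cdot,K),cw)$ equals $cw$ outside $\bigcup Z_s$ and satisfies $\xi\ge c|x|-C$ on each $T_s$.*

*Proof.* (a) Let $f_B$ be the mean of $f$ on a piece $B$. The pieces have finite volume and finitely many isometry types. So the Poincaré inequality bounds $\int_B(f-f_B)^2$, and $(f_B-f_{B'})^2$ for adjacent pieces, by a uniform multiple of the local energy.

If $B$ borders a funnel, $f_B^2$ is bounded by a multiple of the energy on $B$ and the funnel, since a funnel has Neumann spectrum bounded below by $1$. If $B$ is in a reservoir, $f_B^2$ is bounded by a multiple of $\int_B|\nabla f|^2+\int_{B\cap K}f^2$.

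Functions on a ball in the trivalent tree satisfy, uniformly in the radius,
$$\sum_{\rm vertices}F^2\le C\Big(\sum_{\rm edges}(dF)^2+\sum_{\rm leaves}F^2\Big).$$
Apply this to each round, assigning to each triangle the mean on a block of that round which contains it. The radii decrease away from the core. So the leaf triangles are not touched again before the zipper, and lie within boundedly many blocks of a funnel.

Every remaining piece lies within boundedly many steps of a round or a funnel. Since the graph of pieces has bounded degree, all these estimates have bounded overlap. Summing them proves (a).

(b) As $D$ grows, the reservoirs exhaust an infinite cyclic cover of a finite-volume manifold made of two blocks. Such a cover has $\lambda_0=0$.

(c) Fix a wire. Give the triangles $QA_lA_{l+1}$, $PA_lA_{l+1}$ and $PQA_l$ the label $|l|$. Give the $j$-th generation of the tree on $A_lA_{l+1}$ the label $\min(|l|+j,w)$. Temporary triangles of a flip-flop inherit a neighbouring label, and all other triangles have label $w$.

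Labels change boundedly across a piece. To leave $Z_s$ from its reservoir, a path must reach label $w/4$ or cross at least $w/4-O(1)$ rounds. Each curve other than a sensor lies in boundedly many blocks, so a unit path in $N^\circ$ meets boundedly many pieces. Both assertions follow. ∎

Fix $D$ so that $\mathcal R(f_D)<\min\{1/(2C_0),\,0.19\}$. Then $\nu=\sqrt{1-\lambda}\in[0.9,1]$.

For a complex number $\tau'$, let $X_s(\tau')$ be the interior of the manifold obtained by attaching to $Z_s\cap N^\circ$ a full rank two horocusp with lattice $\ell_0\langle1,i\tau'\rangle$.

**Proposition 5.** *For all large $w$, uniformly in $g$, the following holds. If $2\eta\le\operatorname{Re}(\tau_s^*-\tau')\le1$, then $X_s(\tau')$ carries a compactly supported function with $\mathcal R<\lambda$.*

*Proof.* Constants are independent of $w$ and $g$. Choose $o_s\in T_s$ at $x=0$, and normalize the ground state $u$ of $N$ by $\max_su(o_s)=1$. By Harnack's inequality $u\le C$ on $K$. The $Z_s$ are isometric and their widths agree to within $\eta$. So it suffices to treat a sensor with $u(o_s)=1$, assuming $\eta\le\operatorname{Re}(\tau^*_s-\tau')\le2$.

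**Step 1: the energy in a cusp.** Place $T_s$ at height $y=1$. A Fourier mode of frequency $\kappa$ extends to an $L^2$ solution of $(\Delta+\lambda)f=0$ with the factor $yK_\nu(|\kappa|y)/K_\nu(|\kappa|)$, read as $y^{1-\nu}$ when $\kappa=0$. The energy $\int(|\nabla f|^2-\lambda f^2)$ of this extension has multiplier
$$\nu-1+\frac{|\kappa|K_{\nu-1}(|\kappa|)}{K_\nu(|\kappa|)}=\nu-1+\int_0^\infty\Big(\frac1t-\frac1{t+|\kappa|^2}\Big)\omega(t)\,dt.$$
Here $\omega(t)=2\pi^{-2}\big(J_\nu(\sqrt t)^2+Y_\nu(\sqrt t)^2\big)^{-1}$, and the equality is the Grosswald–Ismail formula [G, I]. Uniformly in $\nu\in[0.9,1]$, we have $\omega\asymp t^\nu$ for $t\le1$ and $\omega\asymp t^{1/2}$ for $t\ge1$.

For $f\in H^1(N^\circ)$, let $E(f)$ be the total energy of $f$ with these extensions. Then
$$E(f)=\int_{N^\circ}(|\nabla f|^2-\lambda f^2)+\sum_s\Big[(\nu-1)\int_{T_s}f^2+\frac12\iint\Theta_s(\zeta,\zeta')\big(f(\zeta)-f(\zeta')\big)^2\Big].$$
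The positive kernel $\Theta_s$ is the integral against $\omega(t)\,dt$ of the kernel of $(t-\Delta_{T_s})^{-1}$.

This kernel is the sum of the meridian translates of the corresponding kernel $\Theta$ on the cylinder $\mathbb C/\ell_0\mathbb Z$. Fourier expansion along the longitude gives, at separation $|x|\ge1$,
$$\Theta=\vartheta(|x|)+O(e^{-|x|}),\qquad \vartheta(x)=\int_0^\infty\frac{e^{-x\sqrt t}}{2\ell_0\sqrt t}\,\omega(t)\,dt.$$
Thus $\vartheta$ is decreasing, and for $x\ge1$,
$$\vartheta(x)\le Cx^{-2.8},\qquad-\vartheta'(x)\ge cx^{-4}.\tag9$$
In terms of the flat distance $d$, we get $\Theta_s\le Cd^{-2.8}$ for $d\ge1$. The growth of $\omega$ gives $\Theta_s\le Cd^{-3}$ for $d\le1$.

Put $\|f\|^2=\int_{N^\circ}f^2+\sum_s\int_{T_s}f^2$. Lemma 4(a), the bound $\lambda<1/(2C_0)$ and the trace inequality give
$$\|f\|^2\le C\Big(E(f)+\int_Kf^2\Big).\tag{10}$$
Also $E\ge0$. Since $u$ is an eigenfunction, every bounded Lipschitz $\psi$ satisfies
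$$E(\psi u)=\int_{N^\circ}|\nabla\psi|^2u^2+\frac12\sum_s\iint\Theta_s\,\big(\psi(\zeta)-\psi(\zeta')\big)^2u(\zeta)u(\zeta').\tag{11}$$

**Step 2: localizing $u$.** We use Agmon's method of weights. Put $\varrho=L+\xi$ and $\phi=\varrho^{9/4}$, where $L$ is large. We claim that
$$E(\phi u)\le o(1)\|\phi u\|^2\quad\text{as }L\to\infty,\text{ uniformly in }w,g.\tag{12}$$
For the first term of (11), this holds because $|\nabla\phi|\le9\phi/(4L)$. For the second, we bound the operator on $L^2(T_s)$ with kernel
$$\Theta_s(\zeta,\zeta')\,\frac{(\phi(\zeta)-\phi(\zeta'))^2}{\phi(\zeta)\phi(\zeta')}.$$
Let $\varrho_-=\min(\varrho(\zeta),\varrho(\zeta'))$.

- Where $d\le\varrho_-$, the kernel is at most $C\Theta_s\min(d^2,d)/L$. By Schur's test this part has norm $O(1/L)$.
- Where $d>\varrho_-$, it is at most $Cd^{-0.55}\varrho_-^{-9/4}$. This part has squared Hilbert–Schmidt norm at most $CL^{-0.1}\int_{T_s}\varrho^{-9/2}$, which tends to zero by Lemma 4(c).

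This proves (12). Fix $L$ large. Then (10) and (12) give $E(\phi u)\le C$.

Let $\chi\ge0$ be a piecewise linear function of $\phi$, equal to $1$ where $\xi\le cw/3$ and to $0$ where $\xi\ge2cw/3$, with $c$ as in Lemma 4(c). Its slope is $O(w^{-9/4})$. Comparing the two instances of (11) gives $E(\chi u)\le Cw^{-9/2}$.

The function $\chi u$ is a sum of functions supported in the different $Z_s$. Their energies add and are nonnegative. So its part $f$ in our chosen $Z_s$ satisfies
$$E(f)\le Cw^{-9/2},\qquad f\ge0,\qquad\int_{T_s}f\ge c>0,$$
the last by Harnack's inequality.

**Step 3: changing the meridian.** Put $W=\ell_0\operatorname{Re}\tau_s^*\asymp w$. On $T_s$, the support of $f$ lies in $|x|\le W/4+O(1)$, so we may regard $f$ as a function on the cylinder. The only part of $E(f)$ that depends on the meridian is
$$-\sum_{j\ne0}\iint\Theta(\zeta-\zeta'+ji\ell_0\tau_s^*)\,f(\zeta)f(\zeta').$$
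Replace $\tau_s^*$ by $\tau'$. Each separation $|x-x'+jW|$ is comparable to $|j|w$, and it decreases by at least $\ell_0\eta$. By (9), the new energy is at most
$$Cw^{-9/2}-\big(c\eta w^{-4}-Ce^{-cw}\big)\Big(\int_{T_s}f\Big)^2.$$
This is negative for large $w$. The extended function lies in $H_0^1(X_s(\tau'))$, so a compactly supported approximation has $\mathcal R<\lambda$. ∎

## 8. Proof of Theorem A

We may assume $a>1$, and we choose $D$ so that also $\mathcal R(f_D)<a(2-a)$. Fix $w$ as in Proposition 5, and fix any genus $g$ large enough for the construction.

Filling the ordinary cusps of $N$ with a large coefficient $k$ gives $\rho_k^*\in AH(S)$. This filling identifies each curve of the stack with a simple curve on $S$, and each block group with a subsurface group. The identification depends on $k$.

Let $\mathcal U_k$ be the set of $\rho\in AH(S)$ such that:

- **(U1)** every hidden curve has length at most $1$;
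- **(U2)** every controlled block lies in its chart, with $|\epsilon_x-\epsilon_x^*|\le m^{-2}$ for all its curves;
- **(U3)** the filling equation (3) holds for geared curves and active trimmers, and $\sigma_z\operatorname{Im}\epsilon_z\ge0$ for walls.

Since the chart is small, controlled curves have length less than $1$ on $\mathcal U_k$. For large $k$ we have $\rho_k^*\in\mathcal U_k$, and $\liminf\lambda_0(\rho_k^*)\ge\lambda$ by Lemma 2.

**$\mathcal U_k$ is compact.** The curves of $\mathcal T^+$ form a pants decomposition, and each is crossed by the curve it replaced. Together these curves fill $S$, and all are hidden or controlled. Since $\mathcal U_k$ is closed, (F4) applies.

**Strict inequalities in (U1) and (U2) give an interior point of $\mathcal U_k$ in $AH(S)$.** We must check that (U3) persists nearby. For a curve filled with coefficient $n$, the quantity $(n+i\tau_x)\ell_x$ always lies in $2\pi i\mathbb Z$. So it is locally constant up to sign, and likewise for $m'$. By (7) and (U2), a wall has $\operatorname{Re}\epsilon_z<0$. If $\operatorname{Im}\epsilon_z$ vanished, the wall would be elliptic, which is impossible in $AH(S)$.

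**Ordinary curves have length tending to zero as $k\to\infty$, uniformly on $\mathcal U_k$.** For an ordinary curve $x$, let $x^-$ be the curve it replaces and $x^+$ the curve that replaces it. Both cross $x$. Both are hidden or controlled, unless $x$ is an intermediate curve of a zipper.

In the top zipper, we instead take $x^+$ to be the flip of the first later edge that shares a triangle with the edge that produced $x$. This curve crosses $x$, as one sees in the pentagon formed by the three triangles involved. It is hidden, or is $z_0$ or $z_1$. The only curve in between that crosses $x$ is its immediate successor, which is not filled. Treat the bottom zipper symmetrically.

In every case, the filled curves between $x^-$ and $x^+$, other than $x$, are disjoint from $x$ and not isotopic to it. Thus at the level of $x^-$, the curve $x^+$ is changed by $\pm k$ twists about $x$ and by a fixed number of powers of twists about such curves. Each of these other twists fixes a curve crossing $x$, so its powers have bounded displacement in the annular complex of $x$.

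The projections of $x^-$ and $x^+$ are therefore at distance at least $k-O(1)$. Both have length at most $1$, so (F3) proves the assertion.

**Claim.** *If $k\to\infty$ along a sequence, $\rho_k\in\mathcal U_k$ and $\liminf\lambda_0(\rho_k)\ge\lambda$, then $\rho_k$ is eventually interior to $\mathcal U_k$.*

Pass to a subsequence on which the controlled coordinates converge to $\epsilon$. The limit on each controlled block is discrete and faithful, by the Chuckrow–Jørgensen theorem, so it has no elliptics. Hence the ordinary coordinates of $\epsilon$ vanish. The active trimmers take their values in $N$, since their equations have unique small solutions.

The holonomy of $Z_s$ converges to the standard one, and its meridian parameter converges to $\tau_s(\epsilon)$. If $\operatorname{Re}(\tau_s^*-\tau_s(\epsilon))\ge2\eta$, Proposition 5 and Lemma 1 give $\limsup\lambda_0(\rho_k)<\lambda$, contrary to hypothesis. Therefore, for all sensors and walls,
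$$\operatorname{Re}\big(h_s(\epsilon^*)-h_s(\epsilon)\big)<2\eta,\qquad\sigma_z\operatorname{Im}(\epsilon_z^*-\epsilon_z)\le\sigma_z\operatorname{Im}\epsilon_z^*.$$
Lemma 3 and (8) give $\|\epsilon-\epsilon^*\|_\infty<m^{-2}$. So (U2) is eventually strict. So is (U1), because every hidden curve is ordinary or controlled. This proves the claim.

**Conclusion.** By the claim there is $\lambda'\in(0,\lambda)$ such that, for all large $k$, every point of $\mathcal U_k$ with $\lambda_0\ge\lambda'$ is interior.

By Lemma 1, $\lambda_0$ is upper semicontinuous on $AH(S)$. It attains its maximum on $\mathcal U_k$ at some $\hat\rho_k$, and $\lambda_0(\hat\rho_k)\ge\lambda_0(\rho^*_k)>\lambda'$ for large $k$. So $\hat\rho_k$ is a local maximum of $\lambda_0$ on $AH(S)$. It is geometrically finite by (F1).

Lemma 1, applied to a reservoir, gives $\lambda_0(\hat\rho_k)<a(2-a)$ for large $k$. Hence $\delta(\hat\rho_k)>a>1$. By Theorem B, $\hat\rho_k$ has no cusps. It is therefore a non-Fuchsian local minimum of $\delta$ on $QF(S)$.

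The systole of $\hat\rho_k$ is positive and tends to zero. So these points lie in infinitely many mapping class group orbits, which proves (1).

Define $t\in(1,2)$ by $t(2-t)=\lambda'$. For large $k$, the set $\mathcal U_k\cap\{\delta<t\}$ is nonempty, open and closed in $\{\delta<t\}\subset QF(S)$. It is thus a union of components. The supremum of the systole on such a component is positive, is invariant under mapping classes, and tends to zero as $k\to\infty$. This proves (2). ∎
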